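\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb, amsmath}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bR}{\overline{R}}

\title{Null Stars and Rational Curves on Real Fano Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bend-and-break is Mori's method for replacing a curve on a projective variety by one of smaller degree. It relies on an algebraically closed ground field. We prove a bend-and-break theorem for real curves without real points, by summing a second variation over the rays of two regular stars. Together with a recent existence theorem of Wu, it shows that every smooth Fano variety of dimension $n$ over a real closed field contains a geometrically rational curve of anticanonical degree at most $2n$. This bound is optimal for every $n$. We also prove the Manin--Koll\'ar conjecture for smooth Fano varieties over nonreal function fields of curves over arbitrary real closed fields, and answer a question of Benoist and Wittenberg on the real integral Hodge conjecture.
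\end{abstract}

\section{Introduction}

A Fano variety is a smooth, projective, geometrically connected variety $X$ whose anticanonical class $-K_X$ is ample. Over an algebraically closed field, a theorem of Mori \cite{Mori} provides a rational curve $C\subset X$ with $-K_X\cdot C\le \dim X+1$. The bound comes from bend-and-break. A curve of large degree moves with a point held fixed, the resulting family is not complete, and at its boundary the curve splits into pieces. Over $\R$ this reasoning stops at the second step, since a variety that is not complete can have a compact set of real points.

Two related problems concern the real case. Koll\'ar asked whether every rationally connected real variety of positive dimension, in particular every real Fano variety, contains a geometrically rational curve (see \cite{AK, BW1}). The answer is positive if there is a real point \cite{Kol99}. The conjecture of Manin and Koll\'ar, combined with a conjecture of Lang \cite{Lang}, predicts more. If $B$ is a curve without rational points over a real closed field $R$, then every smooth projective rationally connected variety over $R(B)$ should have a rational point (see \cite[\S 0.5]{Benoist}). For $R=\R$, Witt \cite{Witt} proved this for conics and Benoist \cite{Benoist} for quartic del Pezzo surfaces. Very recently Wu \cite{Wu} proved the whole statement for $R=\R$, and Beraldo \cite{Beraldo} proved Lang's conjecture on hypersurfaces over nonreal function fields over $\R$.

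Passing from $\R$ to all real closed fields amounts to bounding the degrees of these curves and points uniformly in families. Such bounds are not automatic. Several existence theorems that hold over $\R$ are false over non-archimedean real closed fields, even for rationally connected threefolds \cite{Benoist, BW2}. For instance, Benoist and Wittenberg proved the real integral Hodge conjecture for real Fano threefolds without real points, and left open whether it holds over other real closed fields \cite[Theorem E and Introduction]{BW2}. To the best of our knowledge, no real analogue of Mori's bound was known for Fano varieties in general.

We prove that the optimal bound in dimension $n$ is $2n$. We also settle both problems for Fano varieties over every real closed field. The new ingredient is a bend-and-break theorem for real curves without real points. In the applications, Wu's theorem supplies a first curve of uncontrolled degree, and our theorem lowers the degree.

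The method has a parallel in the work of Ambartsoumian and Latifi Jebelli \cite{AL} on the star transform. They observed that an expression of degree less than $m$, symmetric in the $m$ rays of a regular star, does not change when the star is rotated. From this they deduced a statement about the real zero set of a polynomial. A similar invariance, with $m=3$, holds for the second derivative of the equations of a curve. Summing over a regular star of deformations leaves only the rotation invariant part of that derivative. On a curve without real points there is a second regular star, whose invariant part is the opposite one. The second order obstructions along the six rays therefore add up to zero, and the real deformations of the curve obey a maximum principle.

Here is the plan of the paper. Section \ref{sec:def} fixes the terminology. In Section \ref{sec:bb} we prove the bend-and-break theorem. Section \ref{sec:curves} contains the optimal bound for rational curves, and Section \ref{sec:points} treats rational points over function fields. In Section \ref{sec:ihc} we answer the question of Benoist and Wittenberg. Some additional remarks are collected in Section \ref{sec:remarks}.

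\section{Definitions}\label{sec:def}

Throughout, $R$ is a real closed field and $\bR=R(\sqrt{-1})$. A curve over $R$ is called \textbf{geometrically rational} if it becomes an integral rational curve over $\bR$. We denote by $\Gamma$ the conic $x^2+y^2+z^2=0$.

In this section and the next one, $B$ is a smooth, projective, geometrically connected curve of genus $g$ over $\R$ with $B(\R)=\emptyset$. Complex conjugation on $B(\C)$ is denoted by $\sigma$. For a function $u$ on $B(\C)$ we write $u^\sigma(b)=\overline{u(\sigma b)}$.

\begin{definition}
A \textbf{real bundle} is a holomorphic vector bundle $T$ on $B(\C)$ with an antiholomorphic, fiberwise antilinear involution $\sigma$ covering the conjugation. For a section $y$ put $y^\sigma(b)=\sigma\,y(\sigma b)$. We call $y$ \textbf{real} if $y^\sigma=y$.
\end{definition}

\begin{definition}
A finite family $Y_1,\ldots,Y_m$ of real sections of $T$, not all zero, is a \textbf{null star} if
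\begin{equation}\label{eq:null}
\sum_{i=1}^m Y_i(b)\otimes Y_i(b)=0\quad\mbox{in } T_b\otimes_\C T_b\ \mbox{ for every } b\in B(\C).
\end{equation}
The corresponding \textbf{star operator} acts on a smooth map $\Phi$, defined on an open set of real sections, by
\begin{equation}
\cS\Phi(\xi)=\sum_{i=1}^m \frac{d^2}{dt^2}\Big|_{t=0}\Phi(\xi+tY_i).
\end{equation}
\end{definition}

\begin{definition}
A \textbf{fibration} of relative dimension $n\ge1$ is a surjective real morphism $\pi:\cX\to B$, where $\cX\subset\PP^N_\R$ is a smooth projective variety of pure dimension $n+1$. Let $H=\mathcal{O}_{\cX}(1)$ and $K_\pi=K_{\cX}-\pi^*K_B$. The \textbf{degree} and the \textbf{anticanonical degree} of a section $s$ of $\pi$ are
\begin{equation}
h(s)=\deg s^*H,\qquad \delta(s)=-\deg s^*K_\pi .
\end{equation}
\end{definition}

The real sections of $\pi$ are the holomorphic sections $B(\C)\to\cX(\C)$ that commute with conjugation. The map $\pi$ is a submersion along any section $s$, and $\delta(s)$ is the degree of the pullback $s^*T_\pi$ of the vertical tangent bundle.

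Fix a point $b_0\in B(\C)$ and a smooth positive area form $\mu$ of total mass one. Let $\gamma\in L^1(B(\C))$ be a Green function, i.e.
\begin{equation}\label{eq:green}
\int\gamma\,dd^cv=\int v\,d\mu-v(b_0)\quad\mbox{for all } v\in C^\infty(B(\C)).
\end{equation}
Let $\Omega$ be the Fubini--Study form on $\PP^N(\C)$, whose pullback to $\C^{N+1}\setminus\{0\}$ is $dd^c\log|z|^2$.

\begin{definition}
The \textbf{characteristic} of a section $s$ is
\begin{equation}
\Psi(s)=\int_{B(\C)}\gamma\; s^*\Omega .
\end{equation}
For a real section $s$, we denote by $\cM(s)$ the set of real sections $s'$ with
$$
h(s')=h(s),\qquad \delta(s')=\delta(s),\qquad s'(b_0)=s(b_0).
$$
\end{definition}

We give $\cM(s)$ the topology of uniform convergence. By the Cauchy estimates, $\Psi$ is continuous on it.

\section{Bend-and-Break without Real Points}\label{sec:bb}

In this section we show that a real section of large anticanonical degree can be replaced by one of smaller degree. The idea is the following. If there is no real section of smaller degree, then $\cM(s)$ is compact and $\Psi$ attains its maximum there. The star operator of a null star annihilates the equations of $\cM(s)$, while it is positive on $\Psi$. This is impossible at a maximum. Since $\cM(s)$ may be very singular, we will carry out the argument on a larger manifold and impose the equations through a penalty term.

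We begin with the algebra of null stars.

\subsection{Null Stars and Their Construction}

\begin{lemma}\label{lem:star}
Let $Y_1,\ldots,Y_m$ be vectors in a complex vector space with $\sum Y_i\otimes Y_i=0$. Let $f$ be a holomorphic map from an open subset of that space to a Hermitian vector space. Then $\sum_i d^2f(Y_i,Y_i)=0$. Moreover, wherever $f\neq0$,
\begin{equation}\label{eq:levi}
\sum_i d^2\left(\log|f|^2\right)(Y_i,Y_i)=2\sum_i\frac{|df(Y_i)^\perp|^2}{|f|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to the complex line $\C f$.
\end{lemma}

\noindent\textbf{Proof.} The form $d^2f$ is complex bilinear, which gives the first statement. For a smooth real function $\varphi$ we have
$$
d^2\varphi(Y,Y)=2\operatorname{Re}\sum_{p,q}\varphi_{z_pz_q}Y^pY^q+2\sum_{p,q}\varphi_{z_p\bar z_q}Y^p\overline{Y^q}.
$$
The first term disappears after summation over $i$. For $\varphi=\log|f|^2$ the second term equals $2|df(Y)^\perp|^2/|f|^2$. $\hfill\blacksquare$\\

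The absence of real points enters through a classical fact, which goes back to Witt \cite{Witt}.

\begin{lemma}\label{lem:u}
There is a meromorphic function $u$ on $B(\C)$ of degree at most $g+1$ with $uu^\sigma=-1$.
\end{lemma}

\noindent\textbf{Proof.} Since $B(\R)=\emptyset$, there is a $\sigma$-invariant divisor class that contains no $\sigma$-invariant divisor, and its degree is congruent to $g+1$ modulo $2$ (see \cite[Proposition 2.2]{GH}). Adding a multiple of $b+\sigma b$, we may assume that the degree is $g+1$. By the Riemann--Roch theorem the class contains an effective divisor $\Delta$. Choose $u$ with $\operatorname{div}u=\sigma\Delta-\Delta$. Then $uu^\sigma$ is a nonzero real constant, which we scale to $\pm1$. If it were $1$, Hilbert's Theorem 90 would give $u=w/w^\sigma$, and the divisor $\Delta+\operatorname{div}w$ would be invariant. $\hfill\blacksquare$\\

For example, $\Gamma(\C)$ is the Riemann sphere with $\sigma z=-1/\bar z$, and one can take $u=z$. From now on we fix $u$, and choose $b_0$ away from its zeros and poles.

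\begin{lemma}\label{lem:exist}
Let $T$ be a real bundle of rank $n+1$ and degree greater than $2n+2g(n+1)$, and let $l\subset T_{b_0}$ be a complex line. Then $T$ has a null star of six holomorphic sections whose values at $b_0$ lie in $l$.
\end{lemma}

\noindent\textbf{Proof.} Let $\Delta$ be the polar divisor of $u$. By the Riemann--Roch theorem, the holomorphic sections of $T$ vanishing on $\Delta$ form a space of dimension at least
$$
\deg T-(n+1)(g+1)+(n+1)(1-g)=\deg T-2g(n+1)>2n.
$$
The requirements $y(b_0)\in l$ and $y(\sigma b_0)\in\sigma l$ are $2n$ complex linear conditions. Hence some $y\neq0$ in this space satisfies them. Both $y$ and $uy$ are holomorphic.

Let $1,\zeta,\zeta^2$, where $\zeta=e^{2\pi \sqrt{-1}/3}$, be the directions of the regular star with three rays. Define
\begin{equation}
Y_{jk}=\zeta^ku^jy+(\zeta^ku^jy)^\sigma,\qquad j=0,1,\quad k=0,1,2.
\end{equation}
These sections are real and holomorphic, and $Y_{jk}(b_0)\in l$. They are not all zero, because $\sum_k\zeta^{-k}Y_{0k}=3y$. Since $\sum_k\zeta^{\pm2k}=0$, only the rotation invariant terms survive in the sum over each star:
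$$
\sum_{k=0}^2Y_{jk}\otimes Y_{jk}=3\,(uu^\sigma)^j\left(y\otimes y^\sigma+y^\sigma\otimes y\right).
$$
By Lemma \ref{lem:u} the expressions for $j=0$ and $j=1$ cancel. $\hfill\blacksquare$

\subsection{A Maximum Principle for Real Sections}

\begin{lemma}\label{lem:max}
Let $s$ be a real section of a fibration of relative dimension $n$, with $\delta(s)>2n+2g(n+1)$. Then there is $s'\in\cM(s)$ with $\Psi(s')>\Psi(s)$.
\end{lemma}

\noindent\textbf{Proof.} Assume, on the contrary, that $\Psi\le\Psi(s)$ on $\cM(s)$.

\vspace{2mm}

\noindent\textbf{Step 1: Coordinates near $s$.} Let $L=s^*H$ and $V=L^{\oplus(N+1)}$. These are real bundles. We give $L$, and hence $V$, a $\sigma$-invariant Hermitian metric. The homogeneous coordinates of $s$ form a nowhere vanishing real holomorphic section $Z$ of $V$. Consider the cones over the fibers,
$$
\mathcal{C}_b=\{z\in V_b\setminus\{0\}:\ [z]\in\pi^{-1}(b)\}.
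$$
Near the image of $Z$, their union is a complex submanifold of $V$ that submerses onto $B(\C)$. The tangent spaces $T_b=T_{Z(b)}\mathcal{C}_b$ form a real subbundle $T\subset V$, and there is an exact sequence
$$
0\longrightarrow\mathcal{O}\cdot Z\longrightarrow T\longrightarrow s^*T_\pi\longrightarrow0 .
$$
Thus $T$ has rank $n+1$ and degree $\delta(s)$.

Let $p:V\to T$ be the orthogonal projection. The map $z\mapsto p(z-Z(b))$ takes a neighborhood of $Z(b)$ in $\mathcal{C}_b$ biholomorphically onto a ball in $T_b$, whose radius can be chosen independent of $b$. Its inverse has the form
$$
E_b(\xi)=Z(b)+\xi+e_b(\xi),\qquad e_b(\xi)\in\ker p,\qquad e_b(\xi)=O(|\xi|^2).
$$
It is smooth in $(b,\xi)$, holomorphic in $\xi$, and commutes with $\sigma$.

For a small section $\xi$ of $T$ put $Z_\xi(b)=E_b(\xi(b))$ and $\cF(\xi)=p\,\bar\partial Z_\xi$. Applying $\bar\partial$ to local holomorphic equations of the cones, we see that $\bar\partial Z_\xi$ takes values in $T_{Z_\xi(b)}\mathcal{C}_b$. The projection $p$ is injective on that space. Hence $Z_\xi$ is holomorphic if and only if $\cF(\xi)=0$.

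On sections of $\ker p$ the operator $p\,\bar\partial$ commutes with multiplication by smooth complex functions, so it is a complex linear bundle map. Therefore
\begin{equation}\label{eq:F}
\cF(\xi)=\bar\partial\xi+Q(\xi),\qquad Q(\xi)(b)=Q_b(\xi(b)),
\end{equation}
where $Q_b$ is holomorphic, depends smoothly on $b$, and vanishes to second order at the origin.

\vspace{2mm}

\noindent\textbf{Step 2: A finite-dimensional manifold.} Fix $0<\alpha<1$. We regard $\cF$ as a smooth map from small real $C^{1,\alpha}$ sections of $T$ to real $C^{0,\alpha}$ forms of type $(0,1)$ with values in $T$. Its differential at $0$ is the Fredholm operator $\bar\partial$. Choose a finite-dimensional complement $\Lambda$ to the image, consisting of smooth real forms. Then $\cF$ modulo $\Lambda$ is a submersion on a neighborhood of $0$. In that neighborhood the set
$$
U=\{\xi:\ \cF(\xi)\in\Lambda\}
$$
is a finite-dimensional manifold, with $T_\xi U=\{Y:\ d\cF_\xi(Y)\in\Lambda\}$. By (\ref{eq:F}) and elliptic regularity, the elements of $U$ are smooth.

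\vspace{2mm}

\noindent\textbf{Step 3: Penalization.} Choose a complex linear form $\ell$ on $V_{b_0}$ with $\ell(Z(b_0))=1$, and define
$$
c(\xi)=\frac{Z_\xi(b_0)}{\ell(Z_\xi(b_0))}-Z(b_0),\qquad
\psi(\xi)=\int\log\frac{|Z_\xi|^2}{|Z|^2}\,d\mu-\log|\ell(Z_\xi(b_0))|^2 .
$$
Suppose that $\cF(\xi)=0$ and $c(\xi)=0$. Then $s_\xi=[Z_\xi]$ is a real section, homotopic to $s$, and $s_\xi(b_0)=s(b_0)$. So $s_\xi\in\cM(s)$. The function $v=\log(|Z_\xi|^2/|Z|^2)$ satisfies $dd^cv=s_\xi^*\Omega-s^*\Omega$ and $v(b_0)=\log|\ell(Z_\xi(b_0))|^2$. By (\ref{eq:green}),
\begin{equation}\label{eq:psi}
\psi(\xi)=\Psi(s_\xi)-\Psi(s)\le0\qquad\mbox{whenever } \cF(\xi)=0 \mbox{ and } c(\xi)=0.
\end{equation}

Let $U_0$ be a compact neighborhood of $0$ in $U$, and let $\|\cdot\|$ denote the $L^2$ norm. For $M\in\mathbb{N}$, let $\xi_M$ be a point of $U_0$ at which
$$
\Phi_M(\xi)=\psi(\xi)-\|\xi\|^4-M\|\cF(\xi)\|^2-M|c(\xi)|^2
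$$
is maximal. We have $\Phi_M(\xi_M)\ge\Phi_M(0)=0$, and $\psi$ is bounded on $U_0$. Hence any limit point $\xi$ of the sequence $\xi_M$ satisfies $\cF(\xi)=0$, $c(\xi)=0$ and $\psi(\xi)\ge\|\xi\|^4$. By (\ref{eq:psi}) it is zero. Thus $\xi_M\to0$ in $C^{1,\alpha}$, and for large $M$ the point $\xi_M$ is a local maximum of $\Phi_M$ on $U$.

\vspace{2mm}

\noindent\textbf{Step 4: The star operator at $\xi_M$.} By (\ref{eq:F}), the differential of $\cF$ at $\xi_M$ is the restriction to real sections of
$$
D_M=\bar\partial+Q'(\xi_M).
$$
This is a complex linear Cauchy--Riemann operator with smooth coefficients, and it commutes with $\sigma$. Since the base is a Riemann surface, $D_M$ defines a new structure of a real bundle on $T$, of the same degree $\delta(s)$.

Let $l\subset T_{b_0}$ be the line that the differential of $E_{b_0}$ at $\xi_M(b_0)$ maps onto $\C\,Z_{\xi_M}(b_0)$. Lemma \ref{lem:exist} gives a null star $Y_1,\ldots,Y_6$ with $D_MY_i=0$ and $Y_i(b_0)\in l$. We scale it so that $\sum\|Y_i\|^2=1$. The map $z\mapsto z/\ell(z)$ is constant on lines through the origin. So at $\xi_M$ we have
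\begin{equation}\label{eq:first}
d\cF(Y_i)=0,\qquad dc(Y_i)=0 .
\end{equation}
The maps $Q_b$ are holomorphic, and $c$ is a holomorphic function of $\xi(b_0)$. Lemma \ref{lem:star} therefore gives
\begin{equation}\label{eq:second}
\cS\cF(\xi_M)=0,\qquad \cS c(\xi_M)=0 .
\end{equation}

By (\ref{eq:first}) there are smooth curves $\eta_i(t)$ in $U$ with $\eta_i(0)=\xi_M$ and $\eta_i'(0)=Y_i$. Put $A=\sum\eta_i''(0)$. Differentiating the relations $\cF(\eta_i(t))\in\Lambda$ twice and adding them, we get $d\cF(A)+\cS\cF(\xi_M)\in\Lambda$. By (\ref{eq:second}) the vector $A$ is tangent to $U$, and so $d\Phi_M(A)=0$. Consequently,
$$
\cS\Phi_M(\xi_M)=\sum_{i=1}^6(\Phi_M\circ\eta_i)''(0)\le0 .
$$

Let us compute the left hand side. By (\ref{eq:first}) and (\ref{eq:second}), the two terms containing $M$ contribute nothing. By (\ref{eq:levi}) for a scalar function, neither does $\log|\ell(Z_\xi(b_0))|^2$. The star operator of $\|\xi\|^4$ is at most $12\|\xi\|^2$. Applying (\ref{eq:levi}) to $f=E_b$ under the integral sign, we arrive at
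\begin{equation}\label{eq:key}
\sum_{i=1}^6\int\frac{|dE(Y_i)^\perp|^2}{|Z_{\xi_M}|^2}\,d\mu\le6\,\|\xi_M\|^2 .
\end{equation}
Here $dE$ is the differential of $E_b$ at $\xi_M(b)$, and $\perp$ refers to the line $\C\,Z_{\xi_M}(b)$.

\vspace{2mm}

\noindent\textbf{Step 5: Passing to the limit.} The sections $Y_i$ depend on $M$. They satisfy $\bar\partial Y_i=-Q'(\xi_M)Y_i$, where $Q'(\xi_M)\to0$ in $C^{0,\alpha}$. By the Schauder estimate they are bounded in $C^{1,\alpha}$, so they converge in $C^1$ along a subsequence. The limits $Y_i^*$ are real holomorphic sections of $T$. They satisfy (\ref{eq:null}) and $\sum\|Y_i^*\|^2=1$.

By (\ref{eq:key}), each $Y_i^*$ is pointwise proportional to $Z$, say $Y_i^*=t_iZ$. The function $t_i$ is holomorphic on $B(\C)$, hence constant. This constant is real, because $Y_i^*$ and $Z$ are real. Now (\ref{eq:null}) reads $\sum t_i^2=0$. So all $Y_i^*$ vanish, which is a contradiction. $\hfill\blacksquare$

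\subsection{Main Result and a Corollary}

\begin{theorem}\label{th:bb}
Let $B$ be a smooth, projective, geometrically connected real curve of genus $g$ with $B(\R)=\emptyset$. Let $s$ be a real section of a fibration $\pi:\cX\to B$ of relative dimension $n$. If
\begin{equation}
\delta(s)>2n+2g(n+1),
\end{equation}
then $\pi$ has a real section $s'$ with $h(s')<h(s)$.
\end{theorem}

\noindent\textbf{Proof.} Assume that there is no such section. The sections of degree $h(s)$ form an open subscheme $W$ of the Hilbert scheme of $\cX$ with Hilbert polynomial $h(s)t+1-g$. That Hilbert scheme is projective over $\R$ (see \cite[Chapter I]{Kol96}).

Let $C\subset\cX$ be a subscheme corresponding to a point in the Euclidean closure of $W(\R)$. It is defined over $\R$, has degree $h(s)$, and has intersection number one with a complex fiber of $\pi$. Hence its cycle is the sum of a section $s'$ and an effective cycle contained in fibers. The section $s'$ is real, being the only component that dominates $B$. By our assumption $h(s')\ge h(s)$, so the cycle in the fibers is zero. Then $s'(B)\subset C$ have the same Hilbert polynomial, and $C=s'(B)$.

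We have shown that $W(\R)$ is compact. The evaluation map $W(\R)\times B(\C)\to\cX(\C)$ is continuous, and $\delta$ is locally constant on $W(\R)$. It follows that $\cM(s)$ is compact, and $\Psi$ attains its maximum at some $s_0\in\cM(s)$. Since $\cM(s_0)=\cM(s)$ and $\delta(s_0)=\delta(s)$, this contradicts Lemma \ref{lem:max}. $\hfill\blacksquare$\\

Applying the theorem to a real section of the smallest degree, we obtain the following.

\begin{corollary}\label{cor:height}
If $\pi$ has a real section, then it has one with $\delta(s)\le2n+2g(n+1)$.
\end{corollary}

\section{Rational Curves on Fano Varieties}\label{sec:curves}

\begin{theorem}\label{th:curves}
Let $R$ be a real closed field and $n\ge1$.
\begin{enumerate}
\item Every Fano variety $X$ of dimension $n$ over $R$ contains a geometrically rational curve $C$, defined over $R$, with
$$
-K_X\cdot C\le2n .
$$
\item There is a Fano variety $X$ of dimension $n$ over $R$ on which every curve defined over $R$ satisfies $-K_X\cdot C\ge2n$.
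\end{enumerate}
\end{theorem}

To use Corollary \ref{cor:height} we need a section to start with. Fano varieties in characteristic zero are rationally connected \cite{Campana, KMM}, so it is provided by the following result from \cite{Wu}.

\vspace{2mm}

\noindent\textbf{Theorem (Wu)} \textsl{Let $B$ be a smooth, projective, geometrically connected curve over $\R$ with $B(\R)=\emptyset$. Every smooth projective rationally connected variety over $\R(B)$ has a rational point.}

\vspace{2mm}

We will also use the Tarski--Seidenberg principle \cite[Chapter 5]{BCR} in this form: a morphism of schemes of finite type over $\mathbb{Q}$ that is surjective on $\R$-points is surjective on $R$-points.

For Part 1 it is enough to find a smooth conic over $R$ and a morphism from it to $X$ of anticanonical degree between $1$ and $2n$. Indeed, the image is then geometrically rational by L\"uroth's theorem.

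\vspace{3mm}

\noindent\textbf{Proof (of Part 1, when $X(R)=\emptyset$).} Suppose first that $R=\R$. By Wu's theorem, the fibration $\Gamma\times X\to\Gamma$ has a real section. By Corollary \ref{cor:height} with $g=0$, there is a real morphism $f:\Gamma\to X$ with $-\deg f^*K_X\le2n$. It is not constant, since $X(\R)=\emptyset$.

Now let $R$ be arbitrary. Choose a finitely generated $\mathbb{Q}$-algebra $A\subset R$ and a smooth projective family of Fano varieties $X_S\to S=\operatorname{Spec}A$, whose base change to $R$ is $X$. Let $W\to S$ be the scheme of morphisms from $\Gamma$ to the fibers, of anticanonical degree between $1$ and $2n$. It is of finite type. By the previous paragraph, $X_S\sqcup W\to S$ is surjective on $\R$-points, and hence on $R$-points. The $R$-point of $S$ given by $A\subset R$ does not lift to $X_S$. So it lifts to $W$. $\hfill\blacksquare$

\vspace{3mm}

\noindent\textbf{Proof (of Part 1, when $X(R)\neq\emptyset$).} This case follows from known results, by Koll\'ar's method of smoothing conjugate curves \cite{Kol99}. If $X_{\bR}\cong\PP^n$, then $X\cong\PP^n_R$, and a line has anticanonical degree $n+1\le2n$.

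Otherwise, the theorem of Cho, Miyaoka and Shepherd-Barron \cite{CMS} states that a general point of $X_{\bR}$ lies on a rational curve of anticanonical degree at most $n$. All rational curves of such degree through a general point are free \cite[II.3]{Kol96}. Since $X$ is smooth, $X(R)$ is Zariski dense, and we can choose that point in $X(R)$.

The curve and its conjugate then define an $R$-morphism $f$ from the pair of lines $\Gamma_0=\{x^2+y^2=0\}\subset\PP^2_R$ to $X$. Its anticanonical degree lies between $1$ and $2n$. The bundle $f^*T_X$ is globally generated on both lines, so $H^1(\Gamma_0,f^*T_X)=0$. Therefore the scheme of morphisms from the conics $x^2+y^2=tz^2$ to $X$ is smooth over the $t$-line at $f$ (see \cite[II.1.7]{Kol96}). By the implicit function theorem over $R$, it has an $R$-point of the same degree with $t\neq0$. $\hfill\blacksquare$

\vspace{3mm}

\noindent\textbf{Proof (of Part 2).} Let $X$ be the quadric $x_0^2+\ldots+x_{n+1}^2=0$. It has no $R$-points, so the intersection of a curve $C\subset X$ with a general hyperplane over $R$ has even degree. Since $-K_X$ is $n$ times the hyperplane class, we get $-K_X\cdot C\ge2n$. $\hfill\blacksquare$\\

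For example, every smooth quartic threefold over a real closed field contains a geometrically rational curve of degree at most $6$.

\section{Rational Points over Function Fields}\label{sec:points}

The bound in Corollary \ref{cor:height} depends only on $n$ and $g$. This allows us to prove the conjecture of Manin and Koll\'ar for Fano varieties with no restriction on the real closed field.

\begin{theorem}\label{th:points}
Let $B$ be a smooth projective connected curve over a real closed field $R$, with $B(R)=\emptyset$. Then every Fano variety $X$ over $R(B)$ has a rational point.
\end{theorem}

\noindent\textbf{Proof.} If $B$ is not geometrically connected, then it is a curve over $\bR$, and the statement follows from \cite{GHS}. So let $B$ be geometrically connected of genus $g$, and let $n=\dim X\ge1$. By resolution of singularities, $X$ is the generic fiber of a morphism $\pi:\cX\to B$, where $\cX\subset\PP^N_R$ is smooth and projective.

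Choose $m\ge1$ such that $-mK_X-H$ is base point free on $X$. After clearing denominators, we find an effective divisor $F$ on $B$, sections $f_1,\ldots,f_r$ of $-mK_\pi-H+\pi^*F$, and a dense open set $B^\circ\subset B$ with two properties. Over $B^\circ$ the morphism $\pi$ is smooth with Fano fibers, and the $f_i$ have no common zero there.

All these data are defined over a finitely generated $\mathbb{Q}$-algebra $A\subset R$. After inverting one element of $A$, they retain the listed properties over every point of $S=\operatorname{Spec}A$, with the same $n$, $g$, $m$ and $\deg F$. Denote by $B_S\to S$ the resulting family of curves.

Let $t\in S(\R)$ be such that $B_t(\R)=\emptyset$. By Wu's theorem and Corollary \ref{cor:height}, the fibration $\pi_t$ has a real section $s$ with $\delta(s)\le2n+2g(n+1)$. One of the $f_i$ does not vanish identically on $s$. Hence $m\delta(s)-h(s)+\deg F\ge0$, and
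\begin{equation}\label{eq:bound}
h(s)\le m\left(2n+2g(n+1)\right)+\deg F .
\end{equation}
The sections satisfying (\ref{eq:bound}) form a scheme $W$ of finite type over $S$. We have shown that $B_S\sqcup W\to S$ is surjective on $\R$-points, so it is surjective on $R$-points. As $B(R)=\emptyset$, the point given by $A\subset R$ lifts to $W$. This lift is a section of $\pi$ defined over $R$. $\hfill\blacksquare$\\

In dimension two this gives the full conjecture.

\begin{corollary}\label{cor:surfaces}
With $B$ as in Theorem \ref{th:points}, every smooth projective rationally connected surface over $R(B)$ has a rational point.
\end{corollary}

\noindent\textbf{Proof.} By the Lang--Nishimura lemma we may assume that the surface is minimal. Then it is a del Pezzo surface or a conic bundle over a smooth conic \cite{Isk}. In the first case Theorem \ref{th:points} applies directly. In the second case it shows that the base is $\PP^1$, and then that a smooth fiber over a rational point has a rational point. $\hfill\blacksquare$

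\section{The Real Integral Hodge Conjecture}\label{sec:ihc}

Let $G=\operatorname{Gal}(\bR/R)$, and let $X$ be a Fano variety of dimension $n$ with $X(R)=\emptyset$. Write $H^k(X,j)$ and $H^k_G(X,j)$ for the ordinary and the equivariant semi-algebraic cohomology of $X(\bR)$ with coefficients in $\Z(j)$. The real integral Hodge conjecture for $1$-cycles on $X$, formulated in \cite{BW1}, asserts in this case that the cycle class map
\begin{equation}\label{eq:cl}
\operatorname{CH}_1(X)\longrightarrow H^{2n-2}_G(X,n-1)
\end{equation}
is surjective. In \cite{BW2} it was proved for $n=3$ and $R=\R$ by Hodge theory, and the case of other real closed fields was left open.

\begin{theorem}\label{th:ihc}
Let $X$ be a Fano variety of dimension $n\ge1$ over a real closed field $R$, with $X(R)=\emptyset$. If $H^{2n-2}(X,n-1)$ is generated by classes of curves on $X_{\bR}$, then the map (\ref{eq:cl}) is surjective. In particular, it is surjective when $n=3$.
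\end{theorem}

\noindent\textbf{Proof.} We use the standard properties of these cohomology groups from \cite[\S 1]{BW1}. There is an exact sequence
$$
H^k(X,j)\xrightarrow{\ \mathrm{N}\ }H^k_G(X,j)\xrightarrow{\ \omega\ }H^{k+1}_G(X,j+1)\longrightarrow H^{k+1}(X,j+1),
$$
where $\mathrm{N}$ is the norm and $\omega$ is multiplication by the nonzero class of $H^1(G,\Z(1))$. Fano varieties are simply connected, so $H^{2n-1}(X,n)=0$. Hence the kernel of
$$
\omega^2:H^{2n-2}_G(X,n-1)\longrightarrow H^{2n}_G(X,n+1)
$$
consists of norms, and these are algebraic by the hypothesis. It remains to find a $1$-cycle whose class is mapped to a generator of the target.

Since $X(R)=\emptyset$, the equivariant cohomology vanishes in degrees above $2n$. So the target is generated by the norm of the class of a point. Let $f:\Gamma\to X$ be the morphism found in Section \ref{sec:curves}. Push-forward commutes with norms, and therefore
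$$
f_*:H^2_G(\Gamma,2)\longrightarrow H^{2n}_G(X,n+1)
$$
is surjective. Its source is the second integral cohomology group of the real projective plane, which is generated by $\omega^2$. By the projection formula, $\omega^2\cdot f_*1=f_*\omega^2$ generates the target. The class $f_*1$ is algebraic, which proves the first statement.

For $n=3$ and $\bR=\C$ the hypothesis is Voisin's theorem on uniruled threefolds \cite{Voisin}. It carries over to any $\bR$ by comparison with $\ell$-adic cohomology for all $\ell$. $\hfill\blacksquare$

\section{Additional Remarks}\label{sec:remarks}

\begin{enumerate}
\item Theorem \ref{th:bb} does not depend on the preprint \cite{Wu}, and makes no positivity assumption on the fibers. Theorems \ref{th:curves}, \ref{th:points} and \ref{th:ihc} use that preprint only through the statement quoted in Section \ref{sec:curves}.

\item We do not prove the Manin--Koll\'ar conjecture for all rationally connected varieties of dimension at least three over a non-archimedean $R$. Corollary \ref{cor:height} still bounds $\delta(s)$ in that generality, but this need not bound $h(s)$ when $-K_X$ is not ample.

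\item Several classical devices appear in the proof of Lemma \ref{lem:max}. The manifold $U$ is a Kuranishi model, and $\Psi$ is a version of the Ahlfors--Shimizu characteristic. Adding the second variations along a vector and its complex multiples goes back to Andreotti and Frankel \cite{AF} and to Lawson and Simons \cite{LS}. The space of real sections has no complex structure, and the null star of Lemma \ref{lem:exist} takes its place. The link between the real integral Hodge conjecture and curves of even genus, of which Section \ref{sec:ihc} uses the simplest case, is due to Benoist and Wittenberg \cite{BW1}.

\item The method requires $B(\R)=\emptyset$. At a real point of $B$, relation (\ref{eq:null}) forces all $Y_i$ to vanish. Since a nonempty $B(\R)$ is infinite, such a curve carries no null star of holomorphic sections.

\item By Theorem \ref{th:curves}, the constant in Theorem \ref{th:bb} is optimal when $g=0$. We do not know the best constant for $g>0$.
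\end{enumerate}

\end{document}
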